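\documentclass[12pt]{article}
\usepackage[a4paper]{geometry}
\usepackage{amsmath,amsthm,amssymb,booktabs}
\usepackage[authoryear]{natbib}
\theoremstyle{plain}
\newtheorem{prop}{Proposition}
\newtheorem{cor}{Corollary}
\newtheorem{assumption}{Assumption}
\DeclareMathOperator{\gmed}{gmed}
\DeclareMathOperator{\med}{median}

\begin{document}
\title{Byzantine Agreement with Optimal Resilience in the Fewest Rounds: Relay Selection and a Graded Median-of-Medians}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent We consider $n$ parties who must agree within $r$ synchronous rounds while up to $t$ of them behave arbitrarily. For $t$ proportional to $n$ and $r\le t$, classical lower bounds show that approximate agreement cannot contract the inputs by a factor below $(c/r)^r$, and that randomized Byzantine agreement fails with at least this probability. Existing protocols do not attain this bound at optimal resilience. Without signatures and with $n=3t+1$ they use three times too many rounds. With signatures and $n=2t+1$ their error is $2^{-\Theta(r)}$. We give a deterministic $r$-round protocol with contraction factor $(C/r)^r$ in both settings. With a common coin it yields Byzantine agreement with a failure probability of the same form. The optimal number of rounds for error $2^{-\kappa}$ is therefore $(1+o(1))\kappa/\log_2\kappa$, and any constant factor above this is attainable with polynomial communication. The protocol applies a median-of-medians to a tree of relayed reports, with inner medians that are graded by the size of their majority.
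\end{abstract}

\noindent\textbf{Keywords:} Approximate agreement; Byzantine agreement; Honest majority; Median-of-medians; Round complexity

\section{Introduction}

Agreement protocols allow a group of parties to reach a common decision when some unknown members of the group are faulty. Their main cost is the number of communication rounds. With $t$ faulty parties among $n$, agreement requires $n>3t$ when messages are unsigned \citep{PSL,FLM}, and $n>2t$ when they can be signed. We refer to these conditions as optimal resilience. Exact deterministic agreement takes $t+1$ rounds \citep{FL,DS}, so a faster protocol must accept some error. In approximate agreement the outputs only need to be close \citep{DLPSW}. In randomized agreement they may differ with small probability \citep{Rabin,FM}. The basic question for both is how small the error can be after $r$ rounds.

The lower bounds date from the 1980s. For $t$ proportional to $n$, the error is at least $(c/r)^r$, as shown by \citet{Fekete} for approximate agreement and by \citet{KY} and \citet{CMS} for randomized agreement. \citet{Fekete} also gives an algorithm that attains this form when $n\ge(4+\epsilon)t$, with messages that grow exponentially in $r$. For $n>3t$, \citet{BDH} obtain the contraction factor $(t/(L(n-2t)))^L$ in $3L$ rounds. \citet{FLL} turn approximate agreement into randomized agreement with a single common coin, and obtain error $2^{-\kappa}$ in $3\kappa/2$ rounds for $n>2t$ with signatures. \citet{GGL} give the first randomized protocol that matches the lower bound up to a constant factor in the number of rounds. It uses signatures and $3L+1$ rounds, and its error is again of order $(t/(L(n-2t)))^L$. This requires $n\ge(2+\epsilon)t$, and at $n=2t+1$ the bound is uninformative for all $L<t$. Recent work extends approximate agreement of this speed to trees \citep{Fuchs}, and studies the different model in which the adversary has full information and there is no common coin \citep{Efron}.

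To our knowledge, two questions have remained open. The first is whether the error can fall faster than exponentially, uniformly in $t$, under a bare honest majority. The second is whether the factor three in the number of rounds can be removed at optimal resilience, in either model. We answer both positively. Table \ref{tab:comp} summarizes the comparison.

\begin{table}[h]
\centering
\caption{\label{tab:comp}Rounds needed for error $2^{-\kappa}$}
\medskip
{\small
\begin{tabular}{llll}
\toprule
 & Resilience & Rounds & Communication\\
\midrule
\emph{Without signatures}\\
\citet{Fekete} & $n\ge(4+\epsilon)t$ & $(1+o(1))\kappa/\log_2\kappa$ & $n^{O(r)}$\\
\citet{BDH} & $n>3t$ & $(3+o(1))\kappa/\log_2\kappa$ & polynomial\\
This paper & $n>3t$ & $(1+\epsilon)\kappa/\log_2\kappa$ & polynomial\\
This paper & $n>3t$ & $(1+o(1))\kappa/\log_2\kappa$ & $n^{O(\log r)}$\\
\midrule
\emph{With signatures}\\
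\citet{FLL} & $n>2t$ & $3\kappa/2$ & polynomial\\
\citet{GGL} & $n\ge(2+\epsilon)t$ & $(3+o(1))\kappa/\log_2\kappa$ & polynomial\\
This paper & $n>2t$ & $(1+\epsilon)\kappa/\log_2\kappa$ & polynomial\\
This paper & $n>2t$ & $(1+o(1))\kappa/\log_2\kappa$ & $n^{O(\log r)}$\\
\midrule
Lower bound & & $(1-o(1))\kappa/\log_2\kappa$ & \\
\bottomrule
\end{tabular}}

\medskip
{\footnotesize Notes: $t$ is proportional to $n$, $\kappa\to\infty$ with $\kappa/\log_2\kappa\le t$, and $\epsilon>0$ is any constant.}
\end{table}

Our starting point is the median-of-medians estimator of \citet{LSW}, a form of the repeated median of \citet{Siegel}. They have one estimate for each tuple of instrumental variables, and it is reliable when all instruments in the tuple are valid. A single median over all tuples requires most tuples to be valid. They instead arrange the tuples in a tree and take medians one index at a time, so that each level only requires a majority of valid instruments. The result is then used to select the instruments to be discarded. In our setting the instruments are parties, and a tuple is a path along which a value is relayed. We use their argument twice: to pass exact values up the tree from honest relays, and to do the same from faulty relays that have not yet been discarded.

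An ordinary median preserves exact values, but it does not reduce disagreement. We therefore keep an ordinary median at the root only. The inner medians return a value together with a grade, which increases linearly with the lead of that value. Each inner level then multiplies the disagreement by a constant times the fraction of relays that are in doubt at that level. A local test ensures that each faulty party is in doubt at no more than four levels of the entire protocol, outside a bounded number of exceptional blocks of rounds.

Several components have precedents in distributed computing. Nested majorities on a relay tree go back to \citet{PSL}, and \citet{Fekete} uses such a tree for approximate agreement. Restarting the tree in blocks and masking detected faults is due to \citet{BDDS}. Charging disagreement to newly detected parties is the method of \citet{Fekete} and \citet{BDH}. Certificates of participation, similar to our tickets, are used by \citet{ELP}, and separate symbols for reports of missing messages by \citet{LR}. What we add is the graded recursion and its analysis, which give almost one contraction per round without any slack in the resilience.

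Section \ref{sec:model} gives the model and the lower bound. Section \ref{sec:mm} defines the median-of-medians protocol and Section \ref{sec:sel} the selection of relays. Section \ref{sec:rate} derives the rate of convergence, which Section \ref{sec:app} applies to randomized agreement. Section \ref{sec:conc} discusses what remains open. All proofs are in the Appendix.

\textbf{Notation.} The parties are $1,\ldots,n$. A \emph{node} $\sigma$ is a finite sequence of parties, with repetitions allowed. Its \emph{author} is its last entry, and its \emph{children} are the nodes $\sigma l$, $l=1,\ldots,n$. We write $\mathbf e_a$ for the unit vector with coordinate $a$, $\|\cdot\|_1$ for the $l_1$-norm, and $[z]_0^1=\min\{1,\max\{0,z\}\}$. The median of $n$ numbers is their $(\lfloor n/2\rfloor+1)$-th largest.

\section{Model, Approximate Agreement and Lower Bound}
\label{sec:model}

In each round every party can send a message to every party, including itself. Messages arrive by the end of the round and the receiver knows the sender. An adversary corrupts at most $t\ge1$ parties. It may do so adaptively, and it may see all messages of a round before choosing its own. A party is \emph{honest} if it is never corrupted and \emph{faulty} otherwise. We work under one of the following two assumptions, each of which defines a number $w$.

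\begin{assumption}\label{a:plain}
No signatures: $n>3t$, and $w=n-2t$.
\end{assumption}

\begin{assumption}\label{a:sig}
Signatures: $n>2t$, and $w=n-t$. Every party can sign messages, anyone can verify and forward a signature, and signatures of honest parties cannot be forged.
\end{assumption}

\noindent In both cases $w>t$ and $w>n/3$.

In \emph{approximate agreement} each party has a real input and produces a real output. The spread of a set of numbers is its maximum minus its minimum. A deterministic protocol has \emph{contraction factor} $\rho$ if, in every execution, the honest outputs lie between the smallest and the largest honest input, and their spread is at most $\rho$ times the spread of the honest inputs. Let $\rho^*(r)$ be the infimum of $\rho$ over all $r$-round protocols.

In \emph{Byzantine agreement} the inputs and outputs are bits. A protocol fails if two honest outputs differ, or if all honest inputs are equal and an honest output differs from them. As in \citet{FLL} and \citet{GGL}, randomized protocols may use a common coin.

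\begin{assumption}\label{a:coin}
Common coin: for any integer $Q$, one round suffices to give all parties the same uniform element of $\{0,\ldots,Q-1\}$, independent of everything before that round.
\end{assumption}

\noindent Let $\delta^*(r)$ be the infimum of the worst-case failure probability over all $r$-round protocols. The following bound is, up to constants, that of \citet{Fekete}, \citet{KY} and \citet{CMS}. We include their chain argument in the Appendix to make clear that it covers signatures and coins.

\begin{prop}\label{p:lower}
Under Assumption \ref{a:plain} or \ref{a:sig}, with or without Assumption \ref{a:coin}, and for $1\le r\le t$,
\[
\min\{\rho^*(r),\delta^*(r)\}\ge\left(\frac{t}{6nr}\right)^{r+1}.
\]
\end{prop}

\section{The Median-of-Medians Protocol}
\label{sec:mm}

Fix a depth $d\ge1$. The protocol consists of $L$ \emph{blocks} of $d+3$ rounds. Each party $j$ enters a block with a value $v_j$, which in the first block is its input, and leaves it with a new value. Its output is its value after the last block.

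In round $k$ of a block, each party sends to all parties one \emph{statement} for every node of length $k$ of which it is the author. The statement for the node $(j)$ is $v_j$. The statement for $\sigma j$ reports what $j$ recorded for $\sigma$ in the previous round. We write $s_p(\sigma)$ for the record of party $p$. Every statement has a \emph{label}, which is normally the number being relayed. Under Assumption \ref{a:sig}, a statement for a node of length $k$ may instead report that nothing was received. It then has the label $*_k$, which later relays pass on unchanged. The exact rules are given in Section \ref{sec:sel}.

At the end of the block each party evaluates the tree from the bottom up. A \emph{grade vector} is a vector $\gamma\mathbf e_a$, where $a$ is a label and $0\le\gamma\le1$. Given grade vectors $\mathbf x_1,\ldots,\mathbf x_n$, define the \emph{lead} of a label $a$ and the \emph{graded median} by
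\begin{equation}\label{eq:gmed}
\ell(a)=\sum_{l=1}^n\Big(\mathbf x_l(a)-\sum_{a'\ne a}\mathbf x_l(a')\Big),\qquad
\gmed\{\mathbf x_l\}_{l=1}^n(a)=\left[\frac{2\ell(a)}{w}\right]_0^1 .
\end{equation}
If the $\mathbf x_l$ are unit vectors with numerical labels, then $\ell(a)>0$ exactly when a strict majority holds $a$, in which case $a$ is their median. The lead is the folded moment that determines means on star-shaped spaces, see \citet{Hotz}.

\begin{prop}\label{p:gmed}
The graded median is a grade vector. It equals $\mathbf e_a$ if $\ell(a)\ge w/2$, and
\[
\big\|\gmed\{\mathbf x_l\}-\gmed\{\mathbf x'_l\}\big\|_1\le\frac2w\sum_{l=1}^n\|\mathbf x_l-\mathbf x'_l\|_1 .
\]
\end{prop}

\subsection{$d=1$}

To see why the medians must be nested, let $n=2t+1$ and consider a rule that only uses one value per sender. A party that holds $t+1$ zeros and $t$ ones must output $0$, as the zeros may be the honest inputs. If one entry is switched, it must output $1$. A single faulty sender can therefore move the result across the whole range.

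Now let the entry for sender $j$ be the graded median of the $n$ reports $(j,l)$. Suppose that two honest parties read these reports identically, except for relays $l$ in a set $B_2$. Two grade vectors are at distance at most $2$, so by Proposition \ref{p:gmed} the entries for $j$ differ by at most $4|B_2|/w$. This holds for all senders $j$ at once, however many of them are faulty. A median across senders does not enlarge an error that is bounded uniformly over its arguments. The inner median thus supplies the contraction, while the outer median keeps the result within the honest range.

\subsection{General $d$}

Party $q$ first assigns a grade vector $\mathbf x_q(\sigma)$ to each node of length $d+1$. It does so with a \emph{leaf rule}, given in Section \ref{sec:sel}, that uses the last two rounds of the block. For nodes of length $k=d,\ldots,1$ it then sets
\begin{equation}\label{eq:rec}
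\mathbf x_q(\sigma)=\gmed\{\tilde{\mathbf x}_q(\sigma l)\}_{l=1}^n ,
\end{equation}
where the tilde indicates that the coordinate $*_{k+1}$, if present, is set to zero. Nodes of length one then carry numerical labels only. At the root, $q$ computes
\begin{equation}\label{eq:root}
F_q(\theta)=\med\Big\{\sum_{a>\theta}\mathbf x_q(j)(a)\Big\}_{j=1}^n,\qquad
v'_q=\int_0^\infty F_q(\theta)\,d\theta-\int_{-\infty}^0(1-F_q(\theta))\,d\theta .
\end{equation}
The function $F_q$ is a step function with at most $n$ jumps, and $v'_q$ is the new value of $q$.

\begin{prop}\label{p:block}
Suppose that in some block
\begin{enumerate}
\item[(i)] $\mathbf x_q(j)=\mathbf e_{v_j}$ for all honest $j$ and $q$.
\end{enumerate}
Then the new honest values are finite and lie within the range of the old honest values. Suppose in addition that there are sets of parties $B_2,\ldots,B_{d+1}$ such that
\begin{enumerate}
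\item[(ii)] $\mathbf x_q(\sigma)$ is the same for all honest $q$ whenever $\sigma$ has length $k\in\{2,\ldots,d+1\}$ and its author is not in $B_k$.
\end{enumerate}
Then the block multiplies the spread of the honest values by at most
$2\prod_{k=2}^{d+1}(2|B_k|/w)$.
\end{prop}

\section{Selection of the Relays}
\label{sec:sel}

Condition (ii) is only useful if the sets $B_k$ are small. To achieve this, each party $p$ keeps a \emph{trust list} $T_p$, which initially contains all parties and is carried over from block to block. At the end of round $k+2$ of a block, for $k=2,\ldots,d+1$, party $p$ applies a test to every node of length $k$. The author of any node that fails is permanently removed from $T_p$. The test, the leaf rule and the effect of removal depend on the model.

\subsection{Without Signatures}

Under Assumption \ref{a:plain} statements and labels are numbers. The record $s_p(\sigma)$ is the number that the author of $\sigma$ sent to $p$ for this node. It is replaced by $0$ if the message is missing or malformed, or if the author is not in $T_p$ at the start of the round. Party $p$ \emph{confirms} $a$ at $\sigma$ if $s_p(\sigma i)=a$ for at least $n-t$ parties $i$.

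\emph{Test.} The node $\sigma$ passes if there is a number that $p$ confirms at $n-t$ or more children of $\sigma$.

\emph{Leaf rule.} If exactly one number $a$ is confirmed by $q$ at more than $t$ children of $\sigma$, then $\mathbf x_q(\sigma)=\mathbf e_a$. Otherwise $\mathbf x_q(\sigma)=\mathbf 0$.

\subsection{With Signatures}

Under Assumption \ref{a:sig}, number the rounds consecutively across blocks. In round $u-1$, each party $p$ sends a signature on the pair $(j,u)$ to every $j$ that is in $T_p$ at the start of that round. A \emph{ticket} of $j$ for round $u$ consists of signatures on $(j,u)$ by $n-t$ distinct parties.

A \emph{valid statement} for $(j)$ is a signed triple from $j$, made up of the block number, the node and a number. That number is its label. A valid statement for a node $\sigma j$ of length $k\ge2$ is a signed triple from $j$, made up of the block number, the node and a body, together with a ticket of $j$ for the $k$-th round of the block. The body is either a valid statement for $\sigma$, whose label is then inherited, or the word ``none'', in which case the label is $*_k$.

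The record $s_p(\sigma)$ is the valid statement for $\sigma$ that its author sent to $p$ in the proper round. If there are several, $p$ takes the first, and if there is no such statement it records ``none''. Party $p$ uses $s_p(\sigma)$ as the body of its statement for $\sigma p$, whether or not the author of $\sigma$ is in $T_p$. Statements are thus nested inside one another. We say that $p$ \emph{sees} the label $a$ at $\sigma$ if one of the records $s_p(\sigma l)$ or $s_p(\sigma li)$ contains a statement for $\sigma$ with label $a$.

\emph{Test.} The node $\sigma$ passes if $p$ sees exactly one label at $\sigma$, and at least $n-t$ of the records $s_p(\sigma l)$ contain a statement for $\sigma$.

\emph{Leaf rule.} If the records $s_q(\sigma l)$, $l=1,\ldots,n$, contain at least one statement for $\sigma$, and all such statements have the same label $a$, then $\mathbf x_q(\sigma)=\mathbf e_a$. Otherwise $\mathbf x_q(\sigma)=\mathbf 0$.

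\subsection{Properties of the Selection}

Honest parties need not have the same trust lists. Define the \emph{exit time} $e_j$ of party $j$ as the first round at the end of which $j$ is on no honest list, with $e_j=\infty$ if there is no such round. For a block that occupies rounds $o+1,\ldots,o+d+3$, let
\begin{equation}\label{eq:B}
B_k=\{j:\ o+k-2<e_j\le o+k+2\},\qquad k=2,\ldots,d+1 .
\end{equation}
Call the block \emph{regular} if at most $w/4$ parties have their exit time in it. In a regular block $|B_k|\le w/4$ for all $k$. These notions are used in the analysis only.

\begin{prop}\label{p:sel}
Under Assumption \ref{a:plain} or \ref{a:sig}, no honest party is ever removed from an honest list, and condition (i) of Proposition \ref{p:block} holds in every block. In every regular block, condition (ii) holds with the sets in (\ref{eq:B}).
\end{prop}

The reason is the one that makes the median-of-medians consistent. A node whose author is honest has a lead of at least $w$ from its honest children. A node whose author is faulty, but which passes the test of even one honest party, has a lead of at least $w-2|B_{k+1}|$. In a regular block this is still enough for the full grade. A party that exited earlier is read in the same way by everyone. Only the parties that are about to exit, or have just done so, can cause disagreement.

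\section{Optimal Rate of Convergence}
\label{sec:rate}

Each faulty party exits at most once. Hence at most three blocks are irregular, and the sizes of all the sets $B_k$ sum to at most $4t$. This gives our main result.

\begin{prop}\label{p:main}
Under Assumption \ref{a:plain} or \ref{a:sig}, let $d\ge1$, $L\ge4$ and $M=d(L-3)$. The median-of-medians protocol takes $L(d+3)$ rounds and has contraction factor at most
\begin{equation}\label{eq:main}
\left(\frac{16\,t}{Mw}\right)^{M}.
\end{equation}
The honest parties send $O(Ln^{d+4})$ statements in total.
\end{prop}

A statement holds at most one number, $d+3$ signatures and $d+2$ tickets. For binary inputs the numbers have $O(Ld\log n)$ bits, see Section \ref{sec:app}. For fixed $d$, communication and computation are therefore polynomial. Different choices of $d$ give the following results.

\begin{cor}\label{c:rate}
Under Assumption \ref{a:plain} or \ref{a:sig}:
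\begin{enumerate}
\item[(a)] There is an absolute constant $C$ such that $\rho^*(r)\le(C/r)^r$ for all $r$. This is attained with $n^{O(\log r)}$ statements. If $t\ge\alpha n$ and $r\le t$, then
\[
\left(\frac{\alpha^2}{72\,r}\right)^r\le\rho^*(r)\le\left(\frac Cr\right)^r .
\]
\item[(b)] As $r\to\infty$, uniformly over all admissible $n$ and $t\ge r$,
\[
-\ln\rho^*(r)=(1+o(1))\,r\ln(nr/t).
\]
\item[(c)] For fixed $d$, the factor $2^{-\kappa}$ is attained in $(1+3/d+o(1))\kappa/\log_2\kappa$ rounds as $\kappa\to\infty$.
\end{enumerate}
\end{cor}

\section{Application: Randomized Byzantine Agreement}
\label{sec:app}

We now use the reduction of \citet{FLL}. The parties run the median-of-medians protocol on their input bits. In block $b$, any number that is not a multiple of $w^{-d(b-1)}$ in $[0,1]$ is treated as malformed. After the last block they draw a common coin $U$ with $Q=w^{dL}$. A party with final value $v$ outputs $1$ if $Qv>U$ and $0$ otherwise.

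\begin{cor}\label{c:ba}
Under Assumption \ref{a:coin} and either Assumption \ref{a:plain} or \ref{a:sig}, this protocol takes $L(d+3)+1$ rounds and fails with probability at most (\ref{eq:main}). All parts of Corollary \ref{c:rate} hold for $\delta^*(r)$ in place of $\rho^*(r)$, with a different absolute constant $C$. In particular, if $t\ge\alpha n$ for fixed $\alpha>0$ and $\kappa\to\infty$ with $\kappa/\log_2\kappa\le t$, the least number of rounds that gives failure probability $2^{-\kappa}$ is
\[
(1+o(1))\,\kappa/\log_2\kappa .
\]
\end{cor}

\section{Conclusions}
\label{sec:conc}

We have shown that optimal resilience carries no asymptotic cost in rounds. For a linear number of faults, the best error after $r\le t$ rounds is $(\Theta(1)/r)^r$, both for $n>3t$ without signatures and for $n>2t$ with signatures. This holds for approximate agreement and, given a common coin, for Byzantine agreement.

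The results are asymptotic in $r$. We have not optimized the constants, and for small $r$ the earlier protocols have better guarantees. We do not determine the best constant in the base. The bound $(C/r)^r$ uses quasi-polynomial communication, and with polynomial communication we lose a factor $1+\epsilon$ in the number of rounds. Whether this loss can be avoided is left open. Finally, signatures and the coin are idealized, and the error of a cryptographic implementation has to be added to our bounds.

\section*{Appendix, Proofs}

\subsection*{Proposition \ref{p:lower}}
\begin{proof}
Let $s=\lfloor t/r\rfloor$ and split the parties into $g=\lceil n/s\rceil$ groups of size at most $s$. A \emph{schedule} specifies binary inputs and a set of messages that are omitted. Apart from these omissions all parties follow the protocol, so no signature is forged. The faulty parties are the senders of omitted messages. All keys and coins are drawn independently of the schedule.

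Call two schedules \emph{$k$-close} if there are groups $S_1,\ldots,S_k$ and $G$ with two properties. First, in both schedules the omissions in round $i\le k$ have their senders in $S_i$, and there are no later omissions. Second, for every value of the randomness, each party outside $G$ has the same view in both schedules at the end of round $k$. For $k\le r$ such schedules have at most $rs\le t$ faulty parties.

For $k<r$, two $k$-close schedules are joined by $2g+1$ steps between $(k+1)$-close schedules, with $S_{k+1}=G$. Starting from the first schedule, omit the round $k+1$ messages from $G$ to one group of receivers at a time. This takes $g$ steps. As $G$ is now silent in round $k+1$, switching to the inputs and earlier omissions of the second schedule changes only the views in $G$. This takes one step. Then restore the omitted messages in $g$ steps.

The fault-free schedules with all inputs $0$ and with all inputs $1$ are joined by $g$ steps between $0$-close schedules. They are therefore joined by schedules $E_0,\ldots,E_N$, with $N=g(2g+1)^r$, in which consecutive members are $r$-close. Since $(r+1)s\le2t<n$, for each $i$ there is a party $p_i$ that is honest in $E_{i-1}$ and $E_i$ and has the same view in both.

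In approximate agreement, $p_1$ outputs $0$ and $p_N$ outputs $1$. The parties $p_i$ and $p_{i+1}$ are both honest in $E_i$, so their outputs differ by at most $\rho$. Hence $N\rho\ge1$. In Byzantine agreement with failure probability $\delta$, let $\pi_i$ be the probability that $p_i$ outputs $1$ in $E_i$, which is the same as in $E_{i-1}$. Then $\pi_1\le\delta$, $\pi_N\ge1-\delta$ and $|\pi_i-\pi_{i+1}|\le\delta$, so $(N+1)\delta\ge1$. Finally, $N+1\le(2g+1)^{r+1}$, and $s\ge t/(2r)$ gives $2g+1\le4nr/t+3\le6nr/t$.
\end{proof}

\subsection*{Proposition \ref{p:gmed}}
\begin{proof}
Let $c_a=\sum_l\mathbf x_l(a)$ and $c=\sum_ac_a$, so that $\ell(a)=2c_a-c$. For $a\ne a'$ we have $\ell(a)+\ell(a')\le0$. At most one label therefore has a positive lead, which gives the first two claims.

Let $\ell'$ denote the leads of the $\mathbf x'_l$ and let $\Delta=\sum_l\|\mathbf x_l-\mathbf x'_l\|_1$. Then $|\ell(a)-\ell'(a)|\le\Delta$ for every $a$. If both graded medians are multiples of the same $\mathbf e_a$, their distance is at most $2\Delta/w$, because $[\cdot]_0^1$ is $1$-Lipschitz. Otherwise they are positive multiples of $\mathbf e_a$ and $\mathbf e_{a'}$ with $a\ne a'$, and their distance is at most
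\[
\frac2w\big(\ell(a)+\ell'(a')\big)\le\frac2w\big(\ell(a)-\ell'(a)\big)\le\frac{2\Delta}{w}.\qedhere
\]
\end{proof}

\subsection*{Proposition \ref{p:block}}
\begin{proof}
Let $\underline v$ and $\overline v$ be the smallest and largest old honest values, and let $q$ be honest. The arguments of the median in (\ref{eq:root}) lie in $[0,1]$. By (i), those with honest $j$ equal $1$ for $\theta<\underline v$ and $0$ for $\theta\ge\overline v$. The honest parties form a strict majority, so the same holds for $F_q$. Thus
\begin{equation}\label{eq:int}
v'_q=\underline v+\int_{\underline v}^{\overline v}F_q(\theta)\,d\theta\in[\underline v,\overline v].
\end{equation}

For honest $p$ and $q$, let $D_k$ be the maximum of $\|\mathbf x_p(\sigma)-\mathbf x_q(\sigma)\|_1$ over nodes of length $k$. We have $D_{d+1}\le2$. For a node of length $k\le d$, condition (ii) shows that only the children with author in $B_{k+1}$ can differ between $p$ and $q$. Setting a coordinate to zero does not increase distances, so Proposition \ref{p:gmed} gives $D_k\le(2|B_{k+1}|/w)D_{k+1}$. Each argument of the median in (\ref{eq:root}) differs between $p$ and $q$ by at most $D_1$. Hence $|F_p(\theta)-F_q(\theta)|\le D_1$ for all $\theta$, and (\ref{eq:int}) gives $|v'_p-v'_q|\le D_1(\overline v-\underline v)$.
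\end{proof}

\subsection*{Proposition \ref{p:sel}}

The following dichotomy is used in both models. Let $\sigma$ have length $k\in\{2,\ldots,d+1\}$ and author $j\notin B_k$. Then either $e_j\le o+k-2$, and we say that $\sigma$ is \emph{excluded}, or $e_j>o+k+2$. In the second case some honest party still trusts $j$ after testing $\sigma$, so $\sigma$ \emph{passed} its test.

\begin{proof}[Proof under Assumption \ref{a:plain}]
\emph{Step 1: honest parties stay on the lists.} Suppose that no honest party has yet been removed from an honest list. Then all statements of honest parties so far have been recorded faithfully by all honest parties. If the honest author of $\sigma$ sent $a$, then $s_p(\sigma li)=a$ for all honest $p,l,i$. So $p$ confirms $a$ at every child with an honest author, and $\sigma$ passes. The claim follows by induction on the rounds.

Call $a$ \emph{backed} at $\sigma$ if there is a set of $n-t$ parties whose honest members $i$ all have $s_i(\sigma)=a$. Two such sets share at least $n-2t>t$ parties, one of which is honest. So at most one number is backed at each node. A number that an honest party confirms is backed. If $l$ is honest and $\sigma$ has length at most $d+1$, then every honest party confirms $s_l(\sigma)$ at $\sigma l$, and this is the number backed there.

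\emph{Step 2: if all honest parties record $a$ at a node $\sigma$ of length $k\le d+1$, then $\mathbf x_q(\sigma)=\mathbf e_a$ for all honest $q$.} For $k=d+1$, party $q$ confirms $a$ at the $n-t$ or more children with honest authors. It can confirm another number only at the remaining children, of which there are at most $t$. The leaf rule therefore gives $\mathbf e_a$. For $k\le d$, all honest parties record $a$ at $\sigma l$ when $l$ is honest. By backward induction these children have the vector $\mathbf e_a$, so $\ell(a)\ge(n-t)-t=w$, and Proposition \ref{p:gmed} applies. Taking $\sigma=(j)$ with $j$ honest gives condition (i).

\emph{Step 3: regular blocks.} We show by backward induction on $k\in\{2,\ldots,d+1\}$ that if $\sigma$ has length $k$ and its author is not in $B_k$, then some $a$ is backed at $\sigma$ and $\mathbf x_q(\sigma)=\mathbf e_a$ for all honest $q$. This implies condition (ii).

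If $\sigma$ is excluded, all honest parties record $0$ and Step 2 applies. Otherwise some honest $p$ confirms a number $a$ at $\sigma l$ for all $l$ in a set $G$ of $n-t$ parties. Then $a$ is the number backed at these children. For honest $l\in G$ this means that $s_l(\sigma)=a$, so $a$ is backed at $\sigma$.

If $k=d+1$, then $q$ confirms $a$ at $\sigma l$ for every honest $l\in G$, and there are at least $n-2t>t$ of these. It can confirm another number only at children with $l\notin G$, of which there are $t$. So $\mathbf x_q(\sigma)=\mathbf e_a$. If $k\le d$, the induction hypothesis gives $\mathbf x_q(\sigma l)=\mathbf e_a$ for all $l\in G\setminus B_{k+1}$. Every other child contributes at least $-1$ to the lead, so
\[
\ell(a)\ge2(n-t-|B_{k+1}|)-n=w-2|B_{k+1}|\ge w/2 ,
\]
and again $\mathbf x_q(\sigma)=\mathbf e_a$.
\end{proof}

\begin{proof}[Proof under Assumption \ref{a:sig}]
\emph{Step 1: honest parties stay on the lists.} Suppose that no honest party has yet been removed from an honest list. Then every honest party has obtained all the tickets it has needed so far, and its statements have been recorded by all honest parties. An honest author signs only one statement for $\sigma$, so only one label can be seen there. Every honest $l$ includes that statement in its own statement for $\sigma l$. Hence $\sigma$ passes, and the claim follows by induction on the rounds.

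We also note the following for honest $q$:
\begin{equation}\label{eq:supp}
\mathbf x_q(\sigma)(a)>0\quad\Longrightarrow\quad\text{$q$ holds a valid statement for $\sigma$ with label $a$,}
\end{equation}
possibly nested inside other statements. For length $d+1$ this is the leaf rule. For length $k\le d$, a positive lead requires $\mathbf x_q(\sigma l)(a)>0$ for some $l$, with $a\ne*_{k+1}$. By backward induction $q$ holds a valid statement for $\sigma l$ with label $a$, and its body is a valid statement for $\sigma$ with that label.

\emph{Step 2: if $\sigma$ has length $k\le d+1$ and its author is honest and used the label $a$, then $\mathbf x_q(\sigma)=\mathbf e_a$ for all honest $q$.} Every valid statement for $\sigma$ has label $a$, and honest relays forward one. This settles the case $k=d+1$. For $k\le d$, backward induction gives the vector $\mathbf e_a$ at all children with honest authors. By (\ref{eq:supp}), the other children can only have mass on $a$ or $*_{k+1}$, and the latter is deleted in (\ref{eq:rec}). So $\ell(a)\ge n-t=w$. Taking $\sigma=(j)$ gives condition (i).

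\emph{Step 3: excluded nodes.} If $\sigma$ is excluded, no honest party signs the pair $(j,o+k)$, where $j$ is the author. Since $t<n-t$, the ticket cannot be formed. There is then no valid statement for $\sigma$, and (\ref{eq:supp}) gives $\mathbf x_q(\sigma)=\mathbf 0$ for all honest $q$.

\emph{Step 4: regular blocks.} We show by backward induction on $k\in\{2,\ldots,d+1\}$ that if $\sigma$ has length $k$ and passed the test of an honest party $p$, which saw the label $a$, then $\mathbf x_q(\sigma)=\mathbf e_a$ for all honest $q$. Together with Step 3 this implies condition (ii). Let $G$ be the set of $l$ for which $s_p(\sigma l)$ contains a statement for $\sigma$. Then $|G|\ge n-t>t$, and these records all have label $a$.

Let $k=d+1$. Some $l\in G$ is honest and sent the same statement to $q$. So the records $s_q(\sigma l)$ contain a statement for $\sigma$ with label $a$. If one of them, say $s_q(\sigma l')$, contained a statement for $\sigma$ with another label, then $p$ would have seen that label in $s_p(\sigma l'q)$. The leaf rule therefore gives $\mathbf e_a$.

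Let $k\le d$ and consider a child $\sigma l$ with $l\notin B_{k+1}$. If it is excluded, then $l\notin G$ and $\mathbf x_q(\sigma l)=\mathbf 0$ by Step 3. Otherwise it passed the test of some honest $p'$, which saw a single label $a'$, and $\mathbf x_q(\sigma l)=\mathbf e_{a'}$ by the induction hypothesis. We identify $a'$ in two cases.
\begin{itemize}
\item Suppose $l\in G$. Party $p$ forwarded $s_p(\sigma l)$ in its statement for $\sigma lp$. So $p'$ saw the label $a$ at $\sigma l$, and $a'=a$.
\item Suppose $l\notin G$. At least $n-t$ of the records $s_{p'}(\sigma li)$ contain a statement for $\sigma l$, which has label $a'$. One of these $i$ is honest, and for it $s_p(\sigma li)=s_{p'}(\sigma li)$. If $a'\ne*_{k+1}$, this record contains a statement for $\sigma$ with label $a'$, which $p$ sees. Hence $a'\in\{a,*_{k+1}\}$.
\end{itemize}
After the coordinate $*_{k+1}$ is deleted, each child with $l\in G\setminus B_{k+1}$ contributes $1$ to $\ell(a)$. The other children with $l\notin B_{k+1}$ contribute at least $0$, and those with $l\in B_{k+1}$ at least $-1$. Therefore
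\[
\ell(a)\ge n-t-2|B_{k+1}|\ge w/2 ,
\]
and $\mathbf x_q(\sigma)=\mathbf e_a$ by Proposition \ref{p:gmed}.
\end{proof}

\subsection*{Proposition \ref{p:main}}
\begin{proof}
By Propositions \ref{p:block} and \ref{p:sel}, every block keeps the honest values within their previous range. Only faulty parties have a finite exit time. Four irregular blocks would require more than $w>t$ exits, so we can choose $L-3$ regular blocks. Let $b_1,\ldots,b_M$ be the sizes of their sets $B_k$. By (\ref{eq:B}), each party belongs to at most four of these sets, so $\sum_ib_i\le4t$. Propositions \ref{p:block} and \ref{p:sel} and the inequality between arithmetic and geometric means bound the contraction factor by
\[
2^{L-3}\prod_{i=1}^M\frac{2b_i}{w}\le2^{M}\left(\frac{8t}{Mw}\right)^M=\left(\frac{16\,t}{Mw}\right)^M .
\]
A block has at most $2n^{d+3}$ nodes, and the statement for each is sent to $n$ parties.
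\end{proof}

\subsection*{Corollary \ref{c:rate}}
\begin{proof}
Given $r$ and $d$, take $L=\lfloor r/(d+3)\rfloor$. Then
\begin{equation}\label{eq:M}
r-M\le\frac{3r}{d+3}+4d .
\end{equation}

(a) Let $d=\lceil\ln r\rceil$. For $r$ above an absolute constant we have $L\ge4$ and $M\ge r/2$. Since $t<w$, the bound (\ref{eq:main}) is at most $(32/r)^M\le(32/r)^r\,r^{r-M}$. By (\ref{eq:M}),
\[
r^{r-M}\le\exp(3r+4\ln^2r+4\ln r)=e^{O(r)},
\]
which gives $(C/r)^r$. For the remaining values of $r$, choose $C\ge r$ and let each party output its input. The lower bound follows from Proposition \ref{p:lower}, because $\alpha/(6r)\ge(\alpha/12)^r$.

(b) Let $d=\lceil\sqrt r\rceil$ and $\Lambda=\ln(nr/t)$, so that $\Lambda\ge\ln r$. By (\ref{eq:M}), $M\ge r-11\sqrt r$, which exceeds $r/2$ for large $r$. Using $w>n/3$ in (\ref{eq:main}), together with Proposition \ref{p:lower}, we obtain for large $r$
\[
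(r-11\sqrt r)(\Lambda-\ln96)\le-\ln\rho^*(r)\le(r+1)(\Lambda+\ln6).
\]

(c) It suffices that $M\log_2(M/16)\ge\kappa$. This holds for some multiple $M$ of $d$ with $M=(1+o(1))\kappa/\log_2\kappa$. The number of rounds is $(M/d+3)(d+3)$.
\end{proof}

\subsection*{Corollary \ref{c:ba}}
\begin{proof}
The grades at nodes of length $d+1$ are integers. By (\ref{eq:gmed}), those at nodes of length one are multiples of $w^{-d}$, and so are the values of $F_q$. If all numerical labels in block $b$ are multiples of $w^{-d(b-1)}$, then by (\ref{eq:int}) the new honest values are multiples of $w^{-db}$ in $[0,1]$. By induction no honest value is ever malformed, Proposition \ref{p:main} applies, and $Qv$ is an integer in $[0,Q]$ for every final honest value $v$.

If all honest inputs are equal, the final honest values equal that input, and so do the outputs. In general, apply Proposition \ref{p:main} to the parties that are uncorrupted just before the coin round. Their values are fixed before $U$ is drawn and have a spread $\eta$ that is at most (\ref{eq:main}). Their outputs differ for exactly $Q\eta$ of the $Q$ values of $U$. Later corruptions only remove parties from this set. The failure probability is therefore at most (\ref{eq:main}).

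The upper bounds of Corollary \ref{c:rate} carry over with $r-1$ in place of $r$. For part (a) we use $(C/(r-1))^{r-1}\le(4C/r)^r$, valid for $r\ge2$ and $C\ge1$. The lower bounds come from Proposition \ref{p:lower}. Finally, part (a) gives $-\log_2\delta^*(r)\ge r\log_2r-O(r)$ for all $r$, and $-\log_2\delta^*(r)\le r\log_2r+O_\alpha(r)$ for $r\le t$. A protocol with $r>t$ already uses more than $\kappa/\log_2\kappa$ rounds. Solving for $r$ proves the last claim.
\end{proof}

\end{document}
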